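\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\title[On embedding into indecomposable spaces]{On embedding Banach spaces without $\ell_\infty$ into indecomposable spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A copy of $c_0$ in $C(K)$ yields a complemented copy of $c_0$ in $C(K\times K)$, and a copy of $\ell_\infty$ is complemented in any Banach space. We consider the general question of which subspaces force a Banach space to have a nontrivial complemented subspace.

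The main result is that only those containing $\ell_\infty$ do. Every Banach space with no copy of $\ell_\infty$ embeds isometrically into an $L_1$-predual on which each operator is a weakly compact perturbation of a multiple of the identity. This characterizes in ZFC the subspaces of indecomposable Banach spaces and answers a question of Argyros and Haydon. We also construct in ZFC, for each $n\geq1$, a compact $K$ such that $C(K)$ contains $c_0(\omega_1)$, while $C(K^m)$ contains a complemented copy of it exactly when $m>n$. This settles two problems of Candido and Koszmider.
\end{abstract}

\maketitle

\section{Introduction}

Given Banach spaces $Y\subseteq X$, one would like to know what the presence of $Y$ implies about the complemented subspaces of $X$. For spaces of a special form it may imply a lot. By the theorem of P. Cembranos (\cite{Cem}) and F. Freniche (\cite{Fre}), a copy of $c_0$ in $C(K)$ produces a complemented one in $C(K\times K)$. E. M. Galego and J. Hagler (\cite{GaHa}) obtained the same for $c_0(\omega_1)$ under Martin's Maximum, provided that $C(K)$ has density $\omega_1$. On the other hand, L. Candido and P. Koszmider (\cite{CK}) showed under $\clubsuit$ that a complemented copy of $c_0(\omega_1)$ may first appear in an arbitrarily high power $C(K^m)$, and asked whether such examples exist in ZFC.

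For general $X$ there is one classical mechanism: a copy of $\ell_\infty$ is complemented wherever it lies. So it cannot lie in an {\sl indecomposable} space, that is, in an infinite dimensional space which is not a direct sum of two infinite dimensional subspaces. The first such space is due to W. T. Gowers and B. Maurey (\cite{GM}), and the first of the form $C(K)$ to Koszmider (\cite{few}). S. Argyros and R. Haydon asked in \cite{AH} whether this is the only mechanism (see also \cite{KS}):
\begin{center}
{\sl Does every Banach space not containing $\ell_\infty$ embed into an indecomposable space?}
\end{center}
Argyros and Th. Raikoftsalis (\cite{AR}) embedded every separable reflexive space into a reflexive indecomposable one. The most general answer known to us is that of Koszmider and Z. Silber (\cite{KS}). It covers the spaces of density at most $\cc=2^\omega$ which do not have $\ell_\infty$ as a quotient, and some particular spaces which do. Indecomposable spaces of arbitrarily large density were constructed under GCH by Koszmider, S. Shelah and M. \'Swi\c etek (\cite{KSS}), but without prescribed subspaces. We answer the question positively for all Banach spaces, in ZFC.

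To state the results we need some terminology. A space is {\sl $\ell_\infty$-free} if it has no subspace isomorphic to $\ell_\infty$. For instance, weakly compactly generated spaces are $\ell_\infty$-free. For an operator $x:c_0\to X$ we write $x_n=x(e_n)$. An operator $S$ defined on $X$ is {\sl unconditionally converging} if $\|Sx_n\|\to0$ for every such $x$. A {\sl Lindenstrauss space} is a space whose dual is isometric to an $L_1$-space. For this it suffices that, for each $\eps>0$, every finite dimensional subspace lies in a subspace $(1+\eps)$-isomorphic to some $\ell_\infty^n$ (\cite{Lin}). Lindenstrauss spaces have the Dunford-Pettis property. By a theorem of W. B. Johnson and M. Zippin (\cite{JZ}) they also have Pe\l czy\'nski's property (V): unconditionally converging operators defined on them are weakly compact.

\begin{theorem}\label{main}
Let $Y$ be an $\ell_\infty$-free Banach space, let $\mu=\max(\dens Y,\cc)$ and let $\kappa>\mu$ be a strong limit cardinal of countable cofinality. There is a Lindenstrauss space $X$ of density $2^\kappa$ which contains $Y$ isometrically and is such that:
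\begin{enumerate}
\item every operator from $X$ into an $\ell_\infty$-free space of density at most $\mu$ is weakly compact,
\item every operator $T:X\to X$ is of the form $cI+W$, where $c\in\R$ and $W$ is weakly compact,
\item $X$ is indecomposable.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $G$ be the space from Proposition \ref{tree}, let $X$ be the space from Proposition \ref{construction} and let $Q:X\to X/Y$ be the quotient map. If $S$ is an operator as in (1), then $\|Sx_n\|\to0$ for every $x:c_0\to X$, because $x$ extends to $G$ and Proposition \ref{tree}(1) applies. So $S$ is weakly compact by property (V).

Given $T$, take $c$ from Proposition \ref{construction}(3) and put $W=T-cI$. Then $QW$ is weakly compact by property (V). The closure $F$ of its range is weakly compactly generated, and has density at most $\cc$ by Proposition \ref{construction}(2). So $Q^{-1}[F]$ has density at most $\mu$ and is $\ell_\infty$-free by Lemma \ref{free}(2). It contains the range of $W$, so (2) follows from (1).

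If $T=cI+W$ is a projection, then $(c^2-c)I$ is weakly compact. As $X$ is not reflexive, $c\in\{0,1\}$, and so one of the projections $T$, $I-T$ is weakly compact. By the Dunford-Pettis property its square is compact, so it has finite rank.
\end{proof}

\begin{theorem}\label{characterization}
For a Banach space $Y$ the following are equivalent:
\begin{enumerate}
\item $Y$ is $\ell_\infty$-free,
\item $Y$ is isometric to a subspace of an indecomposable Lindenstrauss space with the Grothendieck property,
\item $Y$ is isomorphic to a subspace of an indecomposable Banach space.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (1) and apply Theorem \ref{main} with $\kappa=\sup\{\mu,2^\mu,2^{2^\mu},\ldots\}$. All operators from $X$ into $c_0$ are weakly compact, which is the Grothendieck property. Clearly (2) implies (3). Finally (3) implies (1), since $\ell_\infty$ is injective and decomposable.
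\end{proof}

In particular, the complemented copies in results of the Cembranos-Freniche type may come entirely from the tensor product, whatever their size.

\begin{corollary}
For every infinite cardinal $\theta$ there is an indecomposable space $X\supseteq c_0(\theta)$ such that $X\hat\otimes_\eps X$ contains a complemented copy of $c_0(\theta)$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to $Y=c_0(\theta)\oplus\ell_1(\theta)$, which is $\ell_\infty$-free by Lemma \ref{free}. Let $f_\alpha$ and $g_\alpha$ be the unit vectors of the two summands, and let $\phi_\alpha\in X^*$ be Hahn-Banach extensions of the coordinate functionals of $c_0(\theta)$. The formal identity $\ell_1(\theta)\to\ell_2(\theta)$ is $2$-summing, so it extends to an operator $x\mapsto(\psi_\alpha(x))_{\alpha<\theta}$ on $X$. As in \cite{GaHa}, the vectors $f_\alpha\otimes g_\alpha$ span a copy of $c_0(\theta)$, and $z\mapsto\sum_\alpha(\phi_\alpha\otimes\psi_\alpha)(z)\,f_\alpha\otimes g_\alpha$ is a projection onto it.
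\end{proof}

For the powers of a compact space we answer two questions from the introduction of \cite{CK}. A Banach space is {\sl weakly pcc} ({\sl half-pcc}) if all point-finite families of weakly open sets (of open half-spaces) in it are countable. By \cite[Theorem 1.6]{DJP}, it is half-pcc if and only if all its operators into $c_0(\omega_1)$ have separable ranges.

\begin{theorem}\label{powers}
For every $n\geq1$ there is, in ZFC, a scattered compact space $K$ of weight $\cc$ such that $C(K)$ contains $c_0(\cc)$, and $C(K^m)$ contains a complemented copy of $c_0(\omega_1)$ if and only if $m>n$. The space $C(K)$ is half-pcc but not weakly pcc.
\end{theorem}
\begin{proof}
Take $K$ from Proposition \ref{compact}. It is scattered and $(n+1)$-diverse, so $C(K^n)$ is half-pcc by \cite[Proposition 2.3]{CK}. As $C(K^m)$ is complemented in $C(K^{m+1})$ for every $m$, the spaces $C(K^m)$ are half-pcc for $m\leq n$ and contain complemented copies of $c_0(\cc)$ for $m>n$. By \cite[Corollary 4.2]{CK}, if $K$ is scattered and $C(K)$ is weakly pcc, then no $C(K^m)$ contains a complemented copy of $c_0(\omega_1)$.
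\end{proof}

The space of Theorem \ref{main} is obtained by iterating push-outs, a method used in \cite{ACCGM} and \cite{AB}. As in \cite{Hay} and \cite{few}, unwanted operators are eliminated by adding sums of some series and omitting the sums of their images. The use of almost disjoint branches, and of the choice between $u$ and $u+x$, comes from constructions of modules with prescribed endomorphisms (\cite{CG}; compare \cite{KSS}). This eliminates operators only modulo $Y$, because we cannot omit vectors which are already in $Y$. For operators into $Y$ we use a second ingredient, an amalgam of small subspaces of $\ell_\infty$ along the tree of all attempts to map $\ell_\infty$ nontrivially into spaces like $Y$. It is modelled on Kurepa's argument that the tree of chains of a tree has no strictly increasing map back into that tree (see \cite{HV}). We do not know whether $X$ can be taken of the form $C(K)$, or of density $(\dens Y)^\omega$.

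All spaces are real, subspaces are closed and operators are bounded and linear. We write $d(x,E)$ for the distance, $B_E$ for the unit ball and $[x_k]_k$ for the closed span. A set is {\sl weakly precompact} if each sequence in it has a weakly Cauchy subsequence. We often use the fact that $\cc$ has uncountable cofinality. Classical results quoted without a reference can be found in \cite{Die}.

\section{$\ell_\infty$-free spaces and a tree of subspaces of $\ell_\infty$}

We use two known facts.
\begin{enumerate}
\item[(F1)] $E$ is $\ell_\infty$-free if and only if $\|Re_n\|\to0$ for every operator $R:\ell_\infty\to E$ (H. Rosenthal, \cite{Ros}).
\item[(F2)] If $C$ is weakly precompact in an $\ell_1$-sum $(\bigoplus_i E_i)_{\ell_1}$ and $\eps>0$, then there is a finite $F$ such that $\sum_{i\notin F}\|y_i\|<\eps$ for all $(y_i)_i\in C$.
\end{enumerate}
If (F2) failed, norm one functionals supported on disjoint finite sets would define an operator into $\ell_1$ under which $C$ is not relatively compact, contrary to Schur's theorem. The next lemma is also known (see \cite{CaGo} for (2)).

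\begin{lemma}\label{free}\
\begin{enumerate}
\item If $E$ is $\ell_\infty$-free, $M\subseteq\N$ is infinite and $R:\ell_\infty(M)\to E$ vanishes on $c_0(M)$, then $R$ vanishes on $\ell_\infty(M')$ for some infinite $M'\subseteq M$.
\item If $Y\subseteq E$ and both $Y$ and $E/Y$ are $\ell_\infty$-free, then so is $E$.
\item An $\ell_1$-sum of $\ell_\infty$-free spaces is $\ell_\infty$-free.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise an uncountable almost disjoint family of subsets of $M$ yields $\eps>0$ and almost disjointly supported $f_k\in B_{\ell_\infty(M)}$, $k\in\N$, with $\|Rf_k\|>\eps$. Changing finitely many coordinates of each, we make the supports disjoint. Then $a\mapsto R(\sum_k a_kf_k)$, with the sum taken pointwise, contradicts (F1).

(2) Let $R:\ell_\infty\to E$ be an isomorphic embedding and $Q:E\to E/Y$ the quotient map. By (F1) there are an infinite $M$ and $w_n\in E$ with $Qw_n=QRe_n$ and $\sum_{n\in M}\|w_n\|<\infty$. Put $R'a=Ra-\sum_{n\in M}a_nw_n$ for $a\in\ell_\infty(M)$. By (1) applied to $QR'$, the operator $R'$ maps some $\ell_\infty(M')$ into $Y$, which contradicts (F1).

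(3) Apply (F2) to the weakly null sequence $(Re_n)$, and (F1) in each coordinate.
\end{proof}

\begin{proposition}\label{tree}
For every cardinal $\mu\geq\cc$ there is a Banach space $G$ of cardinality at most $2^\mu$ which contains $c_0$ isometrically and is such that:
\begin{enumerate}
\item $\|Re_n\|\to0$ for every operator $R$ from $G$ into an $\ell_\infty$-free space of density at most $\mu$,
\item every separable subspace of $G$ lies in a subspace $G'\supseteq c_0$ of density less than $\cc$ such that all weakly precompact subsets of $G/G'$ have density less than $\cc$.
\end{enumerate}
\end{proposition}
\begin{proof}
Enumerate $\ell_\infty$ as $\{w_\xi:\xi<\cc\}$ and let $W_\xi$ be the closed span of $c_0\cup\{w_\zeta:\zeta<\xi\}$. Let $\T$ be the set of all triples $(E,\xi,S)$, where $E$ is an $\ell_\infty$-free subspace of $\ell_\infty(\mu)$ of density at most $\mu$, $\xi<\cc$, and $S:W_\xi\to E$ is an operator with $\|Se_n\|\not\to0$. Put $(E,\xi,S)\leq(E',\xi',S')$ if $E=E'$, $\xi\leq\xi'$ and $S'$ extends $S$. This is a tree, possibly with many roots, and $|\T|\leq2^\mu$.

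The tree has no chain of cardinality $\cc$. Indeed, the union of such a chain would be a linear map $\ell_\infty\to E$. It would be bounded, because each countable subset of $\ell_\infty$ lies in some $W_\xi$. This contradicts (F1).

For $t=(E,\xi,S)$ put $W_t=W_{\xi+1}$. Form the $\ell_1$-sum of $c_0$ and all the $W_t$. Let $G$ be its quotient by the closed span of the differences of two copies of the same vector, taken in $c_0$ and $W_t$, or in $W_s$ and $W_t$ for $s\leq t$. We obtain contractions $j:c_0\to G$ and $j_t:W_t\to G$ with $j\subseteq j_s\subseteq j_t$ for $s\leq t$. Any family of contractions into one space which is compatible in this sense induces a contraction on $G$. Applied to the inclusions into $\ell_\infty$, this shows that $j$ is an isometric embedding, and we identify $c_0$ with its image. Clearly $|G|\leq2^\mu$.

Suppose that $R:G\to E$ violates (1). We may assume that $E\subseteq\ell_\infty(\mu)$. We construct an increasing sequence $t_\xi=(E,\xi,S_\xi)$, $\xi<\cc$, with $S_\xi=Rj_{t_\xi}|W_\xi$. Put $S_0=R|c_0$ and $S_{\xi+1}=Rj_{t_\xi}$. At a limit $\xi$ let $S_\xi$ be the continuous extension of the union of the previous operators, all of which have norm at most $\|R\|$. The required equality persists because $j_{t_\xi}$ extends $j_{t_\zeta}$ for $\zeta<\xi$. We have obtained a chain of cardinality $\cc$, a contradiction.

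To prove (2), for a downward closed $B\subseteq\T$ let $G_B$ be the closed span of $c_0$ and the ranges of $j_s$ for $s\in B$. Let $q_B:G\to G/G_B$ be the quotient map. Note that $\dens G_B\leq|B|+\omega$. For $t\in\T$ put $B_t=\{s:t\not\leq s\}$ and $q_t=q_{B_t}$. If $D$ is an antichain, then $q_tj_s\neq0$ for at most one $t\in D$, and hence
\begin{equation}\label{antichain}
\sum_{t\in D}\|q_tg\|\leq\|g\|\qquad(g\in G).
\end{equation}
Next we show that, for $B$ downward closed,
\begin{equation}\label{kernel}
\text{if $q_tg=0$ for all $t\notin B$, then $g\in G_B$.}
\end{equation}
Let $D$ be the set of minimal elements of $\T\setminus B$. For $t\in D$ define a contraction $R_t:G\to G/G_B$ by $R_tj=0$, $R_tj_s=q_Bj_s$ if $t\leq s$, and $R_tj_s=0$ otherwise. These conditions are compatible, because $q_Bj_s=0$ for $s<t$. As $R_t$ vanishes on $G_{B_t}$, we have $\|R_tg\|\leq\|q_tg\|$. So by (\ref{antichain}) the sum $\sum_{t\in D}R_t$ converges pointwise to a contraction. It agrees with $q_B$ on $c_0$ and on the range of each $j_s$, hence everywhere. This gives (\ref{kernel}).

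A separable subspace of $G$ lies in $G'=G_{B'}$, where $B'$ is the downward closure of a countable set, so $|B'|<\cc$. Let $C\subseteq G$ have a weakly precompact image in $G/G'$, and put
$$H_k=\{t\in\T\setminus B':\|q_tg\|>1/k\ \text{for some}\ g\in C\}\qquad(k\geq1).$$
For $t\notin B'$ the map $q_t$ factors through $G/G'$. So by (\ref{antichain}) and (F2) the set $H_k$ contains no infinite antichain. It has no chain of cardinality $\cc$ either, so $|H_k|<\cc$ by the Erd\H os-Dushnik-Miller theorem $\cc\to(\cc,\omega)^2$ (\cite{DM}). The set $B=B'\cup\bigcup_kH_k$ has cardinality less than $\cc$. It is downward closed, since $\|q_sg\|\geq\|q_tg\|$ for $s\leq t$. By (\ref{kernel}) we have $C\subseteq G_B$, which proves (2).
\end{proof}

\section{Iterated push-outs and weakly precompact sets}

If $V\subseteq Z$ and $h:V\to E$ is a contraction, the {\sl push-out} is the quotient of $E\oplus_1Z$ by $\{(hv,-v):v\in V\}$. It contains $E$ isometrically, the natural contraction $\iota$ of $Z$ into it extends $h$, and
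\begin{equation}\label{po}
\|x+\iota z\|=\inf_{v\in V}\big(\|x+hv\|+\|z-v\|\big)\qquad(x\in E,\ z\in Z).
\end{equation}
Contractions $R$ on $E$ and $R'$ on $Z$ with $Rh=R'|V$ can be {\sl glued} to a contraction on the push-out.

\begin{definition}\label{iteration}
An {\sl iteration over $Y$} is an increasing sequence $(X_\alpha)_{\alpha\leq\lambda}$ of Banach spaces such that $X_0=Y$, at limit ordinals $X_\alpha$ is the completion of $\bigcup_{\beta<\alpha}X_\beta$, and $X_{\alpha+1}$ is the push-out determined by a separable $V_\alpha\subseteq Z_\alpha$ and a contraction $h_\alpha:V_\alpha\to X_\alpha$. We require that for each $\alpha$
$$\text{either}\quad\dim Z_\alpha<\infty\quad\text{or}\quad\|h_\alpha\|\leq1/4.$$
\end{definition}

Fix such an iteration. Put $X=X_\lambda$, and let $\iota_\alpha:Z_\alpha\to X$ and $Q:X\to X/Y$ be the natural maps. For $A\subseteq\lambda$ let $X_A$ be the closed span of $Y$ and the spaces $\iota_\alpha[Z_\alpha]$ for $\alpha\in A$. This agrees with the previous notation when $A$ is an ordinal. For each $\alpha$ fix a countable $\supp(\alpha)\subseteq\alpha$ with $h_\alpha[V_\alpha]\subseteq X_{\supp(\alpha)}$. As in \cite{AB}, call $A$ {\sl saturated} if $\supp(\alpha)\subseteq A$ for all $\alpha\in A$. Ordinals are saturated, as are unions and intersections of saturated sets. Every separable subspace of $X_\beta$ lies in $X_A$ for some countable saturated $A\subseteq\beta$.

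\begin{lemma}\label{extension}
Let $A$ be saturated.
\begin{enumerate}
\item If $\phi\in B_{X_A^*}$ and $\psi\in B_{X_\beta^*}$ agree on $X_{A\cap\beta}$, then they have a common extension in $B_{X^*}$.
\item If $\alpha\notin A$ and $\supp(\alpha)\subseteq A$, then $X_{A\cup\{\alpha\}}$ is the push-out of $X_A$ and $Z_\alpha$. That is, (\ref{po}) holds for $x\in X_A$, $z\in Z_\alpha$, with $V_\alpha,h_\alpha,\iota_\alpha$ in place of $V,h,\iota$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Extend $\psi$ to $X_\alpha$ by recursion on $\alpha\geq\beta$, keeping the agreement with $\phi$ on $X_{A\cap\alpha}$. If $\alpha\in A$, glue the current functional with $\phi\iota_\alpha$, which is possible because $h_\alpha[V_\alpha]\subseteq X_{A\cap\alpha}$. If $\alpha\notin A$, use the Hahn-Banach theorem.

(2) The inequality $\leq$ is clear. By duality the infimum equals $\phi(x)+\chi(z)$ for some $\phi\in B_{X_A^*}$ and $\chi\in B_{Z_\alpha^*}$ with $\phi h_\alpha=\chi|V_\alpha$. Extend $\phi$ to an element of $B_{X^*}$, restrict it to $X_\alpha$ and glue it with $\chi$. The resulting functional on $X_{\alpha+1}$ agrees with $\phi$ on $X_{A\cap(\alpha+1)}=X_{A\cap\alpha}$. The common extension given by (1) proves the inequality $\geq$.
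\end{proof}

The bound $1/4$ in Definition \ref{iteration} serves the following lemma. It says that, up to a small error, a vector interacts with only finitely many steps from $A$.

\begin{lemma}\label{finite}
Let $A$ be saturated. For every $f\in X$ and $\eps>0$ there is a finite $F\subseteq A$ such that
$$\|x+f\|\geq d(x,X_F)+\tfrac12d(f,X_A)-\eps\qquad\text{for all }x\in X_A.$$
\end{lemma}
\begin{proof}
Call $f$ good if such an $F$ exists for every $\eps$. The set of good vectors is closed, and enlarging $F$ preserves the inequality. Suppose that a finite dimensional subspace $H$ consists of good vectors. Using a finite net in its sphere and homogeneity, we find one $F$ which works for all $f\in H$ with $\eps\|f\|$ in place of $\eps$.

We prove by induction on $\beta$ that all vectors of $X_{A\cup\beta}$ are good. If $f\in X_A$, choose $F$ with $d(f,X_F)<\eps$. Limit steps are clear. So let $\alpha\notin A$ and consider $f=g+\iota_\alpha z$ with $g\in X_{A\cup\alpha}$ and $z\in Z_\alpha$. We omit the index $\alpha$. By Lemma \ref{extension}(2) we have to bound from below the numbers
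$$N(x,v)=\|x+g+hv\|+\|z-v\|\qquad(x\in X_A,\ v\in V).$$
Note that for every $v\in V$
\begin{equation}\label{triangle}
d(f,X_A)\leq d(g+hv,X_A)+\|z-v\|.
\end{equation}

Suppose that $Z$ is finite dimensional. Choose $F$ for $H=\R g+h[V]$ and $\eps\leq1/2$. As $\|g+hv\|\leq\|g\|+\|z\|+\|z-v\|$, we get
\begin{align*}
N(x,v)&\geq d(x,X_F)+\tfrac12d(g+hv,X_A)+(1-\eps)\|z-v\|-\eps(\|g\|+\|z\|)\\
&\geq d(x,X_F)+\tfrac12d(f,X_A)-\eps(\|g\|+\|z\|).
\end{align*}

Suppose that $\|h\|\leq1/4$. Choose $v_0\in V$ with $\|z-v_0\|\leq d(z,V)+\eps$, and choose $F$ for $g+hv_0$ and $\eps$. As $\|h(v-v_0)\|\leq\frac14\|z-v\|+\frac14\|z-v_0\|$, we get
\begin{align*}
N(x,v)&\geq\|x+g+hv_0\|+\tfrac34\|z-v\|-\tfrac14\|z-v_0\|\\
&\geq\|x+g+hv_0\|+\tfrac12\|z-v_0\|-\eps\\
&\geq d(x,X_F)+\tfrac12d(f,X_A)-2\eps.
\end{align*}
In both cases the last step uses (\ref{triangle}), and $f$ is good.
\end{proof}

\begin{proposition}\label{countable}
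If $C\subseteq X$ is bounded and $Q[C]$ is weakly precompact, then $C\subseteq X_A$ for some countable saturated $A$.
\end{proposition}
\begin{proof}
Otherwise there are a continuous increasing chain $(A_i)_{i<\omega_1}$ of countable saturated sets and vectors $f_i\in C\cap X_{A_{i+1}}\setminus X_{A_i}$. Lemma \ref{finite} gives finite $F_i\subseteq A_i$ and rationals $\eps_i>0$ with $\|x+f_i\|\geq d(x,X_{F_i})+\eps_i$ for $x\in X_{A_i}$. By the pressing down lemma there are $i_0<i_1<\ldots$ with the same $F$ and $\eps$. Translating $x$ by elements of $X_F$ and scaling, we get
$$d(x+cf_{i_k},X_F)\geq d(x,X_F)+\eps|c|\qquad(x\in X_{A_{i_k}},\ c\in\R).$$
By induction $d(\sum_kc_kf_{i_k},X_F)\geq\eps\sum_k|c_k|$ for all finite sums. As $Y\subseteq X_F$, the sequence $(Qf_{i_k})_k$ is equivalent to the basis of $\ell_1$, a contradiction.
\end{proof}

\section{A Lindenstrauss space from $\kappa^\omega=2^\kappa$}

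This section is devoted to the following proposition, in which $Y$ need not be $\ell_\infty$-free.

\begin{proposition}\label{construction}
Let $Y$ be a Banach space, $\mu=\max(\dens Y,\cc)$, let $G$ be as in Proposition \ref{tree} and let $\kappa>\mu$ be a strong limit cardinal of countable cofinality. There is a Lindenstrauss space $X\supseteq Y$ of density $2^\kappa$ such that, for the quotient map $Q:X\to X/Y$:
\begin{enumerate}
\item every operator $c_0\to X$ extends to $G$,
\item weakly compact subsets of $X/Y$ have density at most $\cc$,
\item for every operator $T:X\to X$ there is $c\in\R$ such that $Q(T-cI)$ is unconditionally converging.
\end{enumerate}
\end{proposition}

We need some more notation. For a Banach space $E$ put $E^\sharp=E^{**}/E$. An operator $S:E\to F$ induces $S^\sharp:E^\sharp\to F^\sharp$ with $\|S^\sharp\|\leq\|S\|$, and $S^\sharp=0$ if and only if $S$ is weakly compact. If $F\subseteq E$, $w\in F^{**}$ and $x\in E$, then $d(x,F)=d(x,F^{**})\leq\|w-x\|$, so
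\begin{equation}\label{two}
d(w,F)\leq2\,d(w,E).
\end{equation}
Thus $F^\sharp$ embeds isomorphically into $E^\sharp$, and we treat it as a subspace. In particular, closed spans in $F^\sharp$ are the same in both spaces.

Put $P=c_0^\sharp=\ell_\infty/c_0$, and let $P(M)$ be the image of $\ell_\infty(M)$ in $P$. We identify $b\subseteq\N$ with the class of $\chi_b$ in $P$. For an operator $x$ from $c_0$ into a space $X\supseteq Y$ we write
$$\hat x=(Qx)^\sharp:P\to(X/Y)^\sharp.$$
So $\hat x(b)$ is the class of the weak$^*$ sum of $\sum_{n\in b}Qx_n$.

By a {\sl family} we mean an almost disjoint family $\A$ of $\cc$ infinite subsets of $\N$. Let $J(\A)\subseteq\ell_\infty$ be the closed span of $c_0$ and $\{\chi_b:b\in\A\}$. The classes of the $\chi_b$ form the unit vector basis of $J(\A)/c_0=c_0(\A)$. The space $J(\A)$ does not contain $\ell_1$, so its unit ball is weakly precompact.

\begin{proof}[Proof of Proposition \ref{construction}]
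Put $\lambda=2^\kappa$. Then $\lambda=\kappa^\omega=\lambda^\kappa$ and the cofinality of $\lambda$ exceeds $\kappa$. We construct an iteration over $Y$ of length $\lambda$. All its spaces will have cardinality at most $\lambda$.

The first steps are indexed by the tree $\kappa^{<\omega}$, enumerated level by level and identified with an ordinal $\beta_0<\kappa^+$. For $t$ of length $n$ let $Z_t=\ell_\infty^{n+1}$, with basis $e_0,\ldots,e_n$, and let $V_t=[e_k]_{k<n}$. Put
$$h_te_k=u_{t|k}\quad(k<n),\qquad u_t=\iota_te_n,\qquad\supp(t)=\{t|k:k<n\}.$$
For $n>0$ we have $h_t=\iota_{t|(n-1)}$, so $h_t$ is a contraction. Every branch $\eta\in\kappa^\omega$ defines a contraction $u^\eta:c_0\to X_{\beta_0}$ by $u^\eta e_n=u_{\eta|n}$. We say that $\eta$ {\sl leaves} a saturated set $A$ if $\eta|n\notin A$ for some $n$, and hence for all large $n$. A countable saturated set is left by all but at most $\cc$ branches. A branch leaving each of finitely many saturated sets leaves their union.

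For $\beta\geq\beta_0$, a {\sl task} in $X_\beta$ is one of the following:
\begin{enumerate}
\item[(a)] a finite dimensional $H\subseteq X_\beta$ together with an integer $k\geq1$,
\item[(b)] an operator $x:c_0\to X_\beta$ with $\|x\|\leq1/4$,
\item[(c)] a pair $(x,\tau)$, where $x$ is as in (b) and $\tau:U_x\to X_\beta$ is an operator on the closed span $U_x$ of all the $u_t$ and $x_n$.
\end{enumerate}
There are at most $\lambda^\kappa=\lambda$ tasks in $X_\beta$. Split $[\beta_0,\lambda)$ into sets $I_\beta$ of cardinality $\lambda$, for $\beta_0\leq\beta<\lambda$, and list the tasks in $X_\beta$ along $I_\beta\setminus\beta$. At steps with no task we put $Z_\delta=\{0\}$. Since the cofinality of $\lambda$ exceeds $\kappa$, every task in the final space $X$ is a task in some $X_\beta$, and so it is treated at some step. Consider a step $\delta$.

If its task is of type (a), choose $i:H\to\ell_\infty^n$ with $\|f\|\leq\|if\|\leq(1+1/k)\|f\|$ for $f\in H$. Put $Z_\delta=\ell_\infty^n$, $V_\delta=i[H]$ and $h_\delta=i^{-1}$.

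If it is of type (b), put $Z_\delta=G$, $V_\delta=c_0$ and $h_\delta=x$.

Let $\Delta$ denote the set of steps of type (c). At $\delta\in\Delta$ we choose a branch $\eta_\delta$, an operator $v^\delta:c_0\to X_\delta$, a family $\A_\delta$ and a countable saturated $A_\delta\subseteq\delta$. First take a countable saturated $A'_\delta\subseteq\delta$ such that $X_{A'_\delta}$ contains the ranges of $x$ and $\tau x$. Choose $\eta_\delta$ which leaves $A'_\delta$ and each $A_\gamma$ for $\gamma\in\Delta\cap\delta$. This is possible, as at most $|\delta|\cdot\cc<\kappa^\omega$ branches are excluded. Put $u=u^{\eta_\delta}$, and for $v\in\{u,u+x\}$ define
$$\cS_\delta=\overline{\mathrm{span}}\{\hat v^\gamma(b):\gamma\in\Delta\cap\delta,\ b\in\A_\gamma\},\qquad\cH_\delta(v)=\overline{\cS_\delta+\hat v[P]}.$$
Call $\delta$ {\sl successful} if there are $v\in\{u,u+x\}$ and a family $\A$ such that
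\begin{equation}\label{success}
\widehat{\tau v}(b)\notin\cH_\delta(v)\qquad\text{for all }b\in\A.
\end{equation}
In this case let $(v^\delta,\A_\delta)$ be such a pair. Otherwise let $v^\delta=u$ and let $\A_\delta$ be any family. Put
$$Z_\delta=J(\A_\delta),\qquad V_\delta=c_0,\qquad h_\delta=\tfrac15v^\delta.$$
Then $\|h_\delta\|\leq1/4$, because $\|v^\delta\|\leq5/4$. Finally choose $A_\delta$ which contains all the $\eta_\delta|n$ and is such that $X_{A_\delta}$ contains the ranges of $v^\delta$ and $\tau v^\delta$. This makes the branches $\eta_\delta$ distinct.

The construction is complete. Put $X=X_\lambda$, and let $\cS$ be the closed span of all $\hat v^\delta(b)$ for $\delta\in\Delta$ and $b\in\A_\delta$.

\begin{claim}
$X$ is a Lindenstrauss space of density $\lambda$ which satisfies (1).
\end{claim}
At a step of type (a) we have $H\subseteq\iota_\delta[Z_\delta]$, and (\ref{po}) gives $\|z\|/(1+1/k)\leq\|\iota_\delta z\|\leq\|z\|$. So $X$ is a Lindenstrauss space. It has cardinality $\lambda$, and $X_{\delta+1}\neq X_\delta$ for $\lambda$ many $\delta$, so its density is $\lambda$. At a step of type (b) the operator $\iota_\delta$ extends $x$, which gives (1).

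\begin{claim}\label{independent}
Let $\eta_1,\ldots,\eta_m$ be distinct branches leaving a saturated set $A$. Let $v^{(j)}=u^{\eta_j}+x^{(j)}$, where $x^{(j)}:c_0\to X$ and $\|x^{(j)}\|\leq1/4$. Then for all $w\in(X_A/Y)^\sharp$ and $p_1,\ldots,p_m\in P$
$$\Big\|w+\sum_j\hat v^{(j)}(p_j)\Big\|\geq\frac14\sum_j\|p_j\|.$$
In particular $\cS$ is $\ell_\infty$-free.
\end{claim}
Let $q:X\to X/X_A$ be the quotient map. Choose $n_0$ such that the nodes $\eta_j|n_0$ are distinct and outside $A$. If $y_1,\ldots,y_m\in c_0$ are supported on $[n_0,\infty)$, then
\begin{equation}\label{tails}
\Big\|\sum_jqu^{\eta_j}y_j\Big\|=\sum_j\|y_j\|.
\end{equation}
Indeed, let $|y_j|$ attain its maximum at $n_j\geq n_0$. Let $f(\eta_j|n_j)$ be the sign of $y_j(n_j)$, and let $f$ be zero at all other nodes. The nodes $\eta_j|n_j$ are pairwise incomparable, so $e_k\mapsto f(t|k)$ has norm at most one on each $Z_t$. These functionals glue to $\psi\in B_{X_{\beta_0}^*}$ with $\psi|Y=0$ and $\psi(u_t)=f(t)$. It vanishes on $X_{A\cap\beta_0}$. By Lemma \ref{extension}(1) it extends to an element of $B_{X^*}$ vanishing on $X_A$, which proves (\ref{tails}).

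By (\ref{tails}) and (\ref{two}) we have $\|\sum_j(qu^{\eta_j})^\sharp p_j\|\geq\frac12\sum_j\|p_j\|$. The natural contraction $(X/Y)^\sharp\to(X/X_A)^\sharp$ annihilates $w$, so $\|w+\sum_j\hat u^{\eta_j}(p_j)\|\geq\frac12\sum_j\|p_j\|$. It remains to note that $\|\hat x^{(j)}(p_j)\|\leq\frac14\|p_j\|$.

Taking $A=\emptyset$ we see that $\cS$ is isomorphic to $(\bigoplus_{\delta\in\Delta}c_0(\A_\delta))_{\ell_1}$, which is $\ell_\infty$-free by Lemma \ref{free}(3).

\begin{claim}\label{small}
Every weakly precompact $C\subseteq X/Y$ lies in the closed span of a subspace of density less than $\cc$ and countably many of the spaces $Q\iota_\delta[Z_\delta]$, $\delta\in\Delta$. In particular (2) holds.
\end{claim}
Write $C=Q[C']$ with $C'$ bounded. By Proposition \ref{countable}, $C'\subseteq X_A$ for a countable saturated $A$. For $\alpha\in A$ we choose a subspace $Z'_\alpha$ with $V_\alpha\subseteq Z'_\alpha\subseteq Z_\alpha$. If $\alpha$ is of type (b), it is a subspace $G'$ as in Proposition \ref{tree}(2), and otherwise $Z'_\alpha=Z_\alpha$. Since $A$ is countable and the $V_\alpha$ are separable, we can make these subspaces so large that
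$$h_\alpha[V_\alpha]\subseteq\overline{Y+\textstyle\sum_{\beta\in A\cap\alpha}\iota_\beta[Z'_\beta]}\qquad\text{for all }\alpha\in A.$$
By recursion on $\alpha\in A$, gluing with the help of Lemma \ref{extension}(2), we then obtain a contraction
$$\pi:X_A\to L=\Big(\bigoplus_{\alpha\in A}Z_\alpha/Z'_\alpha\Big)_{\ell_1}$$
such that $\pi|Y=0$ and $\pi\iota_\alpha$ is the quotient map onto the $\alpha$-th summand. Let $H$ be the closed span of $Y$ and all the $\iota_\alpha[Z'_\alpha]$. The maps $\iota_\alpha$ induce a contraction $\rho:L\to X_A/H$, and $\rho\pi$ is the quotient map of $X_A$ onto $X_A/H$.

As $\pi$ factors through $Q$, the set $\pi[C']$ is weakly precompact. So for $\alpha$ of type (b) its projection on the $\alpha$-th summand lies in $Z''_\alpha/Z'_\alpha$, for some $Z''_\alpha\supseteq Z'_\alpha$ of density less than $\cc$. The other summands are zero. Applying $\rho$ we see that $C'$ lies in the closed span of $H$ and the spaces $\iota_\alpha[Z''_\alpha]$. The claim follows, since $Z_\alpha$ is finite dimensional at all steps not of type (b) or (c).

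\begin{claim}\label{sums}
If $\A$ is a family and $R:J(\A)\to X/Y$ is an operator, then $(R|c_0)^\sharp(b)\in\cS$ for some $b\in\A$.
\end{claim}
Put $E=X/Y$. By Claim \ref{small} there are an infinite cardinal $\nu<\cc$, a subspace $N_0\subseteq E$ of density at most $\nu$ and a countable $\Delta_0\subseteq\Delta$ such that the range of $R$ lies in the closed span of $N_0$ and the ranges of $Q\iota_\delta$ for $\delta\in\Delta_0$. Let $\mathcal R$ consist of $R$ and these operators $Q\iota_\delta$. For $S\in\mathcal R$ write $S_0=S|c_0$. We may assume that $N_0$ contains the ranges of all the $S_0$.

If $S\in\mathcal R$ has domain $J(\mathcal B)$ and $\phi\in E^*$, then
\begin{equation}\label{regular}
\phi(S\chi_b)=(S_0^{**}\chi_b)(\phi)
\end{equation}
for all but countably many $b\in\mathcal B$. This is because the difference of the two sides comes from a functional on $J(\mathcal B)$ vanishing on $c_0$, that is, from an element of $\ell_1(\mathcal B)$.

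For a subspace $N\subseteq E$ of density at most $\nu$, let $L(N)\subseteq E^{**}$ be the span of $N$ and the ranges of $S_0^{**}$ for $S\in\mathcal R$. There is $D(N)\subseteq B_{E^*}$ of cardinality at most $\nu$ which {\sl norms} $L(N)$, in the sense that $\|w\|=\sup_{\phi\in D(N)}|w(\phi)|$ for $w\in L(N)$. Indeed, for each $f$ from a dense subset of $N$ of cardinality at most $\nu$, and for all $S^1,\ldots,S^m\in\mathcal R$, the set
$$\{(\phi(f),\phi S^1_0,\ldots,\phi S^m_0):\phi\in B_{E^*}\}\subseteq\R\times(\ell_1)^m$$
is norm separable. It is enough to put into $D(N)$ countably many functionals giving a dense subset of each of these sets.

Let $N_{k+1}$ be the closed span of $N_k$ and all $S\chi_b$ such that (\ref{regular}) fails for some $\phi\in D(N_k)$. Put $N=\overline{\bigcup_kN_k}$ and $D=\bigcup_kD(N_k)$, so that $D$ norms $L(N)$. Call a pair $(S,b)$ regular if (\ref{regular}) holds for all $\phi\in D$. At most $\nu$ pairs are not regular, and for those we have $S\chi_b\in N$.

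Choose $b\in\A$ with $(R,b)$ regular, and let $\eps>0$. There are $f\in N$, scalars $c_i$ and finitely many regular pairs $(S^i,b_i)$, with $S^i=Q\iota_{\delta_i}$ and $b_i\in\A_{\delta_i}$, such that $\|R\chi_b-f-\sum_ic_iS^i\chi_{b_i}\|<\eps$. This vector takes the same values on $D$ as
$$R_0^{**}\chi_b-f-\sum_ic_i(S^i_0)^{**}\chi_{b_i}\in L(N),$$
so the latter has norm at most $\eps$. Since $S^i_0=\frac15Qv^{\delta_i}$, passing to $E^\sharp$ gives $d(R_0^\sharp(b),\cS)\leq\eps$. As $\eps$ is arbitrary, the claim follows.

\medskip
From now on fix an operator $T:X\to X$.

\begin{claim}\label{span}
$\inf_nd(QTx_n,[Qx_k]_k)=0$ for every operator $x:c_0\to X$.
\end{claim}
We may assume that $\|x\|\leq1/4$. Let $\delta\in\Delta$ be a step which treats the task $(x,T|U_x)$.

First we show that $\delta$ is not successful. Claim \ref{sums} applied to $QT\iota_\delta$ gives $b\in\A_\delta$ such that $w=\widehat{Tv^\delta}(b)\in\cS$. Given $\eps>0$, find a finite $\Gamma\subseteq\Delta$ and $p_\gamma$ in the span of $\A_\gamma$, for $\gamma\in\Gamma$, with $\|w-s-s'\|<\eps$, where
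$$s=\sum_{\gamma\in\Gamma,\ \gamma\leq\delta}\hat v^\gamma(p_\gamma),\qquad s'=\sum_{\gamma\in\Gamma,\ \gamma>\delta}\hat v^\gamma(p_\gamma).$$
Let $A$ be the union of $A_\delta$ and the sets $A_\gamma$ for $\gamma\in\Gamma\cap\delta$. Then $w-s\in(X_A/Y)^\sharp$, and $\eta_\gamma$ leaves $A$ for every $\gamma>\delta$ in $\Gamma$. By Claim \ref{independent} we have $\sum_{\gamma>\delta}\|p_\gamma\|<4\eps$, so $\|s'\|<5\eps$ and $\|w-s\|<6\eps$. As $s\in\cH_\delta(v^\delta)$ and $\eps$ is arbitrary, $w\in\cH_\delta(v^\delta)$. Thus (\ref{success}) fails for $(v^\delta,\A_\delta)$, and $\delta$ is not successful.

Put $u=u^{\eta_\delta}$ and let $v\in\{u,u+x\}$. We show that
\begin{equation}\label{into}
\text{every infinite $M\subseteq\N$ has an infinite subset $M'$ with }\ \widehat{Tv}[P(M')]\subseteq\hat v[P].
\end{equation}
The branch $\eta_\delta$ leaves all the earlier sets $A_\gamma$. So Claim \ref{independent} gives $\|s+\hat v(p)\|\geq\frac14\|p\|$ for $s\in\cS_\delta$ and $p\in P$. Hence $\cH_\delta(v)$ is the topological direct sum of $\cS_\delta$ and $\hat v[P]$. Take a family of subsets of $M$. If each of its members had a subset $b$, necessarily infinite, with $\widehat{Tv}(b)\notin\cH_\delta(v)$, then these subsets would form a family witnessing that $\delta$ is successful. So $\widehat{Tv}[P(M_1)]\subseteq\cH_\delta(v)$ for some infinite $M_1\subseteq M$. Compose $\widehat{Tv}|P(M_1)$ with the projection onto $\cS_\delta$, which is $\ell_\infty$-free. By Lemma \ref{free}(1) the composition vanishes on some $P(M')$, which proves (\ref{into}).

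Applying (\ref{into}) twice, we get an infinite $M$ such that for every $p\in P(M)$ there are $p_0,p_1\in P$ with
$$\widehat{Tu}(p)=\hat u(p_0),\qquad\widehat{Tu}(p)+\widehat{Tx}(p)=\hat u(p_1)+\hat x(p_1).$$
Then $\widehat{Tx}(p)-\hat x(p_1)=\hat u(p_1-p_0)$. The left side belongs to $(X_{A'_\delta}/Y)^\sharp$ and $\eta_\delta$ leaves $A'_\delta$. So $p_1=p_0$ by Claim \ref{independent}, and $\widehat{Tx}(p)=\hat x(p_1)$.

Let $q$ be the quotient map of $X/Y$ by $[Qx_k]_k$. We have shown that $(qQTx)^\sharp$ vanishes on $P(M)$. So $qQTx$ is weakly compact on $c_0(M)$, and hence compact there. Thus $\|qQTx_n\|\to0$ along $M$, which proves the claim.

\begin{claim}
There is $c\in\R$ such that $Q(T-cI)$ is unconditionally converging.
\end{claim}
Below, $x,x'$ and $z$ are operators $c_0\to X$. Subsequences and linear combinations of their sequences again define such operators. We proceed in three steps.

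(i) {\sl If $Qx_n\to0$, then $QTx_n\to0$.} Otherwise, after passing to a subsequence, there are $x'_n\in Y$ with $\sum_n\|x_n-x'_n\|<\infty$ and $\inf_n\|QTx'_n\|>0$. This contradicts Claim \ref{span} for $x'$.

(ii) {\sl For every $x$ there is $c$ such that $Q(T-cI)x_n\to0$ along a subsequence.} By (i) and the Bessaga-Pe\l czy\'nski theorem we may assume that $(Qx_n)$ is equivalent to the basis of $c_0$. It is enough to show that $\liminf_nd(QTx_n,\R Qx_n)=0$, because the scalars involved are bounded. Otherwise there is $\eps>0$ such that for all large $n$ some norm one functional $\phi_n$ satisfies $\phi_n(Qx_n)=0$ and $\phi_n(QTx_n)>\eps$. Choose $r>0$ such that $\sup_k|c_k|\leq r$ whenever $\sum_kc_kQx_k$ is within $\eps$ of some $QTx_n$. The sequence $(\phi_nQx)_n$ is bounded in $\ell_1$. By Rosenthal's lemma there is an infinite $M$ with
$$\sum_{k\in M\setminus\{n\}}|\phi_n(Qx_k)|<\frac{\eps}{2r}\qquad(n\in M).$$
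Then $d(QTx_n,[Qx_k]_{k\in M})\geq\eps/2$ for all $n\in M$, contrary to Claim \ref{span}.

(iii) {\sl There is at most one $c$ such that $\inf_n\|Qx_n\|>0$ and $Q(T-cI)x_n\to0$ for some $x$.} Suppose that $c\neq c'$ are witnessed by $x$ and $x'$. Apply (ii) to $x+x'$, obtaining $c''$, and pass to the corresponding subsequence. Then $z=(c-c'')x+(c'-c'')x'$ satisfies $Qz_n\to0$. By (i) we have $Q(T-c'I)z_n\to0$, which means that $(c-c'')(c-c')Qx_n\to0$. Hence $c''=c$. By symmetry $c''=c'$, a contradiction.

Let $c$ be the number from (iii), or $0$ if there is none. For any $x$, each subsequence has a further subsequence along which $\|Qx_n\|$ either tends to zero or is bounded away from zero. By (i) in the first case, and by (ii) and (iii) in the second, $Q(T-cI)x_n\to0$ along a still further subsequence. So $Q(T-cI)x_n\to0$. This proves (3) and the proposition.
\end{proof}

\section{The spaces of L. Candido and P. Koszmider without $\clubsuit$}

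We recall a definition from \cite{CK}. Given a partition of $\{1,\ldots,m\}$, a point of $K^m$ is {\sl diverse} if its coordinates with indices in different parts are different. A compact space $K$ is {\sl $k$-diverse} if, for every $m$ and every partition into at most $k$ parts, each $\omega_1$-sequence of diverse points has a diverse cluster point. We refine a metric topology, as in Examples 2.15 and 2.16 of \cite{DJP}, but after replacing each point by finitely many. The alternating measures below are those of \cite[Proposition 2.1]{CK}.

\begin{proposition}\label{compact}
For every $n\geq1$ there is a scattered $(n+1)$-diverse compact Hausdorff space $K$ of weight $\cc$ such that $C(K)$ contains $c_0(\cc)$ and $C(K^{n+1})$ contains a complemented copy of $c_0(\cc)$.
\end{proposition}
\begin{proof}
Let $\Omega=2^\N\times\{0,\ldots,n\}$ and let $\pi:\Omega\to2^\N$ be the projection. We apply $\pi$ to tuples coordinatewise. A {\sl requirement} consists of a finite nonempty $I\subseteq\N$, a map $c:I\to\{0,\ldots,n\}$ and a countable $D\subseteq\Omega^I$ such that:
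\begin{itemize}
\item $y_s\neq y_{s'}$ whenever $y\in D$ and $c(s)\neq c(s')$,
\item the closure of $\pi[D]$ contains $\cc$ points any two of which differ in all coordinates.
\end{itemize}
List the requirements in type $\cc$, each cofinally often. We construct an increasing sequence $(L_\xi)_{\xi<\cc}$ of zero-dimensional locally compact Hausdorff spaces with $L_\xi\subseteq\Omega$ and $|L_\xi|\leq|\xi|+\omega$. Each will be open in the later ones, and $\pi$ will be continuous on each. Start with $L_0=\emptyset$ and take unions at limits.

Suppose that the $\xi$-th requirement satisfies $D\subseteq L_\xi^I$. Choose $(r_s)_{s\in I}$ in the closure of $\pi[D]$ with no coordinate in $\pi[L_\xi]$, and choose $y^j\in D$ with $\pi(y^j_s)\to r_s$ for all $s$. Passing to a subsequence, we may assume that different $y^j$ have no points in common. The points $y^j_s$ form a countable closed discrete subset of $L_\xi$. So we can choose, one by one, compact open neighbourhoods $O(y^j_s)$ which are disjoint for distinct points and whose images under $\pi$ have diameter at most $2^{-j}$. For $s\in I$ and $1\leq i\leq n$ add the point $(r_s,i)$, with the basic neighbourhoods
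$$\{(r_s,i)\}\cup\bigcup\{O(y^j_{s'}):j\geq k,\ r_{s'}=r_s,\ c(s')=i\}\qquad(k\in\N).$$
These sets are compact and $\pi$ remains continuous. Points in different fibres of $\pi$ are separated by $\pi$, and the new points in one fibre have disjoint neighbourhoods. Finally, whether or not $D\subseteq L_\xi^I$, choose $t_\xi\in2^\N$ not used so far and add the $n+1$ isolated points of $\pi^{-1}[\{t_\xi\}]$. This defines $L_{\xi+1}$.

Let $K=L\cup\{\infty\}$ be the one-point compactification of $L=\bigcup_{\xi<\cc}L_\xi$. In a nonempty subset of $L$, a point added at the earliest step is isolated, so $K$ is scattered. It has cardinality $\cc$ and $\cc$ isolated points, so it has weight $\cc$ and $C(K)$ contains $c_0(\cc)$. A fibre of $\pi$ receives points at only one step, and it contains at most $n$ nonisolated points. At step $\xi$ above we have $y^j_s\to(r_s,c(s))$ if $c(s)\geq1$. If $c(s)=0$, then $y^j_s\to\infty$, because a cluster point in $L$ would lie over $r_s$, and the neighbourhoods of such points miss the sequence.

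To see that $K$ is $(n+1)$-diverse, let $(y^\alpha)_{\alpha<\omega_1}$ be diverse points of $K^m$ for a partition into at most $n+1$ parts. Passing to an uncountable subsequence, we may assume that each coordinate is either constant, or takes values in $L$ with pairwise distinct images under $\pi$. Let $I$ be the set of coordinates of the second kind. We may assume that $I\neq\emptyset$. Label the parts by distinct elements of $\{0,\ldots,n\}$, and let $c(s)$ be the label of the part containing $s$. The coordinates constantly equal to $\infty$ lie in one part, and if there are any we give that part the label $0$.

Choose a countable $D\subseteq\{y^\alpha|I:\alpha<\omega_1\}$ such that $\pi[D]$ is dense in the set $B=\{\pi(y^\alpha|I):\alpha<\omega_1\}$. Any two points of $B$ differ in all coordinates. So each clopen box with uncountably many points of $B$ contains two arbitrarily small such boxes whose projections on every coordinate are disjoint. The resulting Cantor scheme shows that $(I,c|I,D)$ is a requirement. It is treated at a step $\xi$ so large that $L_\xi$ contains the coordinates of the members of $D$ and all the constant coordinates other than $\infty$. At that step we obtain a sequence of distinct $y^\alpha$ which converges in $K^m$. The $s$-th coordinate of the limit is $(r_s,c(s))\notin L_\xi$ if $s\in I$ and $c(s)\geq1$, it is $\infty$ if $s\in I$ and $c(s)=0$, and it is the constant value if $s\notin I$. So the limit is diverse.

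Now let $p^\xi_0=\infty$, and let $p^\xi_1,\ldots,p^\xi_{n+1}$ be the points over $t_\xi$. Define measures on $K^{n+1}$ by
$$\mu_\xi=\sum_\sigma\mathrm{sgn}(\sigma)\,\delta_{(p^\xi_{\sigma(1)},\ldots,p^\xi_{\sigma(n+1)})},$$
where $\sigma$ runs over the permutations of $\{0,\ldots,n+1\}$. For $f_1,\ldots,f_{n+1}\in C(K)$ and $f_0=1$ we have
$$\mu_\xi(f_1\otimes\cdots\otimes f_{n+1})=\det\big(f_i(p^\xi_j)\big)_{0\leq i,j\leq n+1}.$$
Suppose that this is at least $\eps>0$ in absolute value for infinitely many $\xi$. Then the determinant is nonzero at a cluster point $(\infty,q_1,\ldots,q_{n+1})$ of the corresponding tuples. So $q_1,\ldots,q_{n+1}$ are distinct points of $L$. They are nonisolated and lie in one fibre, which is impossible. By the Stone-Weierstrass theorem, $f\mapsto(\mu_\xi(f))_{\xi<\cc}$ therefore maps $C(K^{n+1})$ into $c_0(\cc)$. The characteristic functions of the isolated points $(p^\xi_1,\ldots,p^\xi_{n+1})$ are biorthogonal to the $\mu_\xi$, so they span a complemented copy of $c_0(\cc)$.
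\end{proof}

\end{document}
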